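\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{AlphTheorem}{Theorem}
\renewcommand{\theAlphTheorem}{\Alph{AlphTheorem}}
\newtheorem{AlphCorollary}[AlphTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}

\title{On the size of uniform families avoiding\\ sunflowers with a kernel of prescribed size}
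\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Duke--Erd\H{o}s problem asks for the largest density $\delta$ of a family of $w$-element subsets of $[n]$ that contains no sunflower with $k$ petals and a kernel of size exactly $\ell$. Adapting a replacement trick of van Dobben de Bruyn and Gijswijt, we determine $\delta$ up to a constant factor in the exponent, uniformly in $n$, $w$ and $\ell$. With $t=w-\ell$ and $u=n-\ell-kt$, we prove that
\[ \log(1/\delta)=\Theta_k\big(1+\min(\ell+1,t)\log(1+u/t)\big) \]
for all $n\geq kw$ and $0\leq\ell<w$. For $k\geq3$, the same holds whenever $u=\Omega(\min(\ell,t))$.

As a consequence, the Frankl--R\"odl forbidden intersection theorem holds for sunflowers with any number of petals. Every family of $(2-\varepsilon)^n$ subsets of $[n]$ contains a $k$-sunflower of each kernel size between $(\frac{k-2}{2k-2}+\eta)n$ and $(\frac12-\eta)n$, where $\varepsilon=\varepsilon(k,\eta)>0$ and $n$ is large. Both ends of this range are optimal. This strengthens the Erd\H{o}s--Szemer\'edi sunflower conjecture, recently proved by Buci\'c, He and Lee, in which the size of the kernel is not specified.
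\end{abstract}

\section{Introduction}

\subsection{Background and prior results}

A \emph{$k$-sunflower} consists of $k$ distinct sets whose pairwise intersections are all equal to one set $K$, the \emph{kernel}. The parts of these sets outside $K$ are the \emph{petals}. In 1977, Duke and Erd\H{o}s \cite{DE} asked how many $w$-element subsets of $[n]$ one can choose without creating a $k$-sunflower whose kernel has a given size $\ell$. For $k=2$ this is the Erd\H{o}s--S\'os forbidden intersection problem, and for $\ell=0$ it is the Erd\H{o}s matching problem.

We parametrize the question by the size $\ell$ of the kernel, the size $t$ of the petals, and the number $u$ of points that the sunflower leaves unused.

\begin{situation}\label{sit}
Let $k\geq2$, $\ell\geq0$, $t\geq1$ and $u\geq0$ be integers. Write
\[ s=k-1,\qquad w=\ell+t,\qquad n=\ell+kt+u,\qquad m=\min(\ell+1,t). \]
\end{situation}

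\begin{definition}
In Situation~\ref{sit}, we call $\sigma=(\ell,t,u)$ a \emph{type}, and we write $V(\sigma)=\binom{[n]}{w}$.
\begin{enumerate}[label=(\alph*)]
\item A \emph{sunflower of type $\sigma$} is a $k$-tuple $(K\cup P_1,\ldots,K\cup P_k)$, where $K,P_1,\ldots,P_k\subseteq[n]$ are pairwise disjoint, $|K|=\ell$, and $|P_i|=t$ for all $i$.
\item A family $\cF\subseteq V(\sigma)$ is \emph{$\sigma$-free} if no sunflower of type $\sigma$ has all its members in $\cF$.
\item The \emph{density} of $\cF$ is $\mu(\cF)=|\cF|/\binom nw$. The largest density of a $\sigma$-free family is denoted by $\delta_k(\sigma)=\delta_k(\ell,t,u)$.
\end{enumerate}
\end{definition}

Most work on this problem concerns sets that are small compared to the ground set. For sets of bounded size, the order of magnitude was found by Frankl and F\"uredi.

\begin{theorem}[\cite{FF85,FF87}]\label{thm:FF}
If $k$, $\ell$ and $t$ are fixed and $n\to\infty$, then $\delta_k(\ell,t,u)=\Theta(n^{-m})$.
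\end{theorem}

For fixed $w$, Brada\v{c}, Buci\'c and Sudakov \cite{BBS} also determined the dependence on $k$. Janzer, Jin, Sudakov and Wu \cite{JJSW} compared the problem with the case of two petals, losing a factor that depends on $k$ and $w$. Kupavskii and Noskov \cite{KN24} extended the asymptotic results of \cite{FF87} to the range $n>f(k,\ell)\,w$, where $f$ is a polynomial, and they obtained exact results in \cite{KN25}. These estimates are much more precise than ours where they apply, but they need $n/w$ to grow with $\ell$.

When $\ell$, $w$ and $n$ are comparable, the case $k=2$ is the subject of two classical theorems. Frankl and Wilson \cite{FW} treated petals of prime power size by linear algebra, and Frankl and R\"odl removed the arithmetic condition.

\begin{theorem}[\cite{FR}]\label{thm:FR}
For every $\eta>0$ there is an $\varepsilon>0$ such that, if $n$ is large and $\eta n\leq\ell\leq(\frac12-\eta)n$, then every family of at least $(2-\varepsilon)^n$ subsets of $[n]$ has two members that meet in exactly $\ell$ points.
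\end{theorem}

Frankl and R\"odl also found $k$ members whose pairwise intersections all have the same \emph{size}. Making the intersections \emph{equal} is much harder, even if their size is left free. That this can be done was conjectured by Erd\H{o}s and Szemer\'edi \cite{ES}. Naslund and Sawin \cite{NS} proved it for $k=3$ with the slice rank method, and Naslund \cite{Nas} combined their tensor with a Frankl--Wilson polynomial to control the petal size in certain prime cases. Karingula and Lovett \cite{KaL} showed that the direct extension of the Naslund--Sawin argument fails for $k\geq4$. The conjecture was settled very recently by Buci\'c, He and Lee.

\begin{theorem}[\cite{BHL}]\label{thm:BHL}
For every $k\geq3$ there is an $\varepsilon>0$ such that, if $n$ is large, then every family of at least $(2-\varepsilon)^n$ subsets of $[n]$ contains a $k$-sunflower.
\end{theorem}

This statement does not bound $\delta_k(\ell,t,u)$, since a family may avoid one kernel size and contain many others. For $k\geq4$, we know of no earlier exponential bound on $\delta_k(\ell,t,u)$ when $\ell$, $t$ and $u$ are proportional to $n$.

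\subsection{Main results}

Our main result shows that a single expression governs both of the regimes above, as well as those in between. Logarithms are natural throughout.

\begin{AlphTheorem}\label{thm:A}
For all $k\geq2$ and $0<\eta\leq1$ there are $c,C>0$ with the following property. Suppose that $u\geq\eta\min(\ell,t)$ in Situation~\ref{sit}, and put $E=m\log(1+u/t)$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\delta_k(\ell,t,u)\leq4k\,e^{-cE}$;
\item if $k\geq3$ or $u\geq\ell$, then $\delta_k(\ell,t,u)\geq e^{-C(1+E)}$.
\end{enumerate}
\end{AlphTheorem}

We always have $\delta_k\leq1-1/k$ (Proposition~\ref{prop:basic}), so the two parts combine to give
\[ \log\big(1/\delta_k(\ell,t,u)\big)=\Theta_{k,\eta}(1+E). \]
If $n\geq kw$, then $u\geq\ell$, so this holds for every kernel size, with constants that depend only on $k$. For $k\geq3$ it also holds as soon as $n$ exceeds the number of points of the sunflower by a factor $1+\eta$. We do not determine the best constants, and for $k\geq3$ we leave open the range $u=o(\min(\ell,t))$, in which the sunflower nearly fills the ground set; see Remark~\ref{rem:open}.

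Theorem~\ref{thm:A}(i) is derived from an explicit bound for special petal sizes. For an integer $r\geq0$, we call $t$ \emph{$r$-admissible} if it is divisible by a prime power greater than $sr$. Here $1$ counts as a prime power, so every $t$ is $0$-admissible. For a $w$-uniform family $\cF$, let $\partial^j\cF$ be the family of all $(w-j)$-sets that lie in a member of $\cF$.

\begin{AlphTheorem}\label{thm:B}
In Situation~\ref{sit}, suppose that $t$ is $r$-admissible and $\ell\geq sr$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\displaystyle\delta_k(\ell,t,u)\leq s\left(\frac{t+sr}{t+\lfloor u/s\rfloor+1}\right)^{r+1}$;
\item every finite $w$-uniform family $\cF$ that contains no $k$-sunflower with a kernel of size $\ell$ satisfies $|\cF|\leq s^{r+2}\,|\partial^{r+1}\cF|$.
\end{enumerate}
\end{AlphTheorem}

For $k=2$, this goes back to Frankl and Wilson \cite{FW} and Frankl and Singhi \cite{FS}. Part (ii) is an analogue of the shadow inequalities of Katona \cite{Kat} for intersecting families and of Frankl \cite{Fra} for families with bounded matching number.

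When all parameters are proportional, we can also count sunflowers. For $\cF\subseteq V(\sigma)$, let $\Lambda(\cF)$ be the probability that a uniformly random sunflower of type $\sigma$ has all its members in $\cF$.

\begin{AlphTheorem}\label{thm:C}
For all $k\geq2$ and $\eta,\gamma>0$ there is an $\varepsilon>0$ with the following property. Suppose that $\ell,t,u\geq\eta n$ in Situation~\ref{sit}, and that $n$ is large. Then every $\cF\subseteq\binom{[n]}w$ with $\mu(\cF)\geq e^{-\varepsilon n}$ satisfies $\Lambda(\cF)\geq e^{-\gamma n}$.
\end{AlphTheorem}

We give two applications. The first contains both Theorem~\ref{thm:FR} and Theorem~\ref{thm:BHL}, neither of which is used in its proof.

\begin{AlphCorollary}\label{cor:D}
For all $k\geq2$ and $\eta>0$ there is an $\varepsilon>0$ with the following property. If $n$ is large and $\ell$ is an integer with
\[ \Big(\frac{k-2}{2k-2}+\eta\Big)n\leq\ell\leq\Big(\frac12-\eta\Big)n, \]
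then every family of at least $(2-\varepsilon)^n$ subsets of $[n]$ contains a $k$-sunflower with a kernel of size exactly $\ell$.
\end{AlphCorollary}

The constants $\frac{k-2}{2k-2}$ and $\frac12$ cannot be improved (Example~\ref{ex:range}). The second application concerns codes. Keevash and Long \cite{KL} showed that large codes contain $k$ words at equal pairwise distances. Over large alphabets, we can prescribe the distance and make all pairs differ in the same positions.

\begin{AlphCorollary}\label{cor:E}
For all $k\geq2$ and $\eta>0$ there are $\varepsilon>0$ and $q_0$ with the following property. If $q\geq q_0$ and $t$ is an integer with $\eta N\leq t\leq(1-\eta)N$, then every code $\cC\subseteq[q]^N$ with $|\cC|\geq q^{(1-\varepsilon)N}$ contains $k$ words that take $k$ different values in each of $t$ positions and agree in all other positions.
\end{AlphCorollary}

\subsection{Overview of the main ideas and organization}

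\paragraph{Main ideas.}
Our starting point is the `replacement trick' of van Dobben de Bruyn and Gijswijt \cite{DG}. To solve a linear system in distinct elements of a set, they begin with a constant solution and exchange some of its entries for entries of other, disjoint solutions. A rank bound shows that every long list of solutions has a member for which an exchange is possible, and random sampling then produces one member for which many exchanges are possible.

We follow this plan for sunflowers, beginning with the degenerate tuple $(F,\ldots,F)$. The points outside $F$ are split at random into $k-1$ pools, and all copies of $F$ but one are replaced, each using new points from its own pool. The petals are then automatically disjoint. The role played in \cite{DG} by tricoloured sum-free sets is taken by the rank of an inclusion matrix, as in \cite{RW,FW}.

The new difficulty is that all replacements must remove the \emph{same} subset $T$ from $F$, and that $|T|$ is prescribed. For this reason we replace $F$ by a linear combination of members of the family. The total coefficient of the members that remove $T$ is then, up to sign, a polynomial of low degree in $T$. The product of these $k-1$ polynomials still has low degree, and a congruence shows that it cannot vanish on all sets of size $t$.

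To pass from admissible to arbitrary $t$, we write $t$ as a sum of admissible numbers and use dependent random choice. This idea is due to Keevash and Long \cite{KL}, who used it to deduce the Frankl--R\"odl theorem from the Frankl--Wilson theorem. To make the estimate uniform, we take three primes of order $m$ and put the rest of $t$ into a single multiple of a power of $3$.

We have consulted only the statement of the theorem in \cite{BHL}, so its proof may have features in common with \S\ref{sec:B}. We claim no novelty for results in which the kernel size is not prescribed.

\paragraph{The constants.}
The proof of Theorem~\ref{thm:A}(i) gives $c\geq(\eta/k)^{O(1)}$, and we have not tried to optimize it. For fixed $w$, Theorem~\ref{thm:B} loses a factor of about $k-1$ or more in the exponent compared to Theorem~\ref{thm:FF}. Apart from standard inequalities, the only external result that we use is a form of the three primes theorem (Theorem~\ref{thm:primes}).

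\paragraph{Organization of the paper.}
After some preliminaries in \S\ref{sec:prelim}, we develop the replacement trick and prove Theorem~\ref{thm:B} in \S\ref{sec:B}. Sums of types are studied in \S\ref{sec:sums}, and are used in \S\ref{sec:upper} to prove Theorem~\ref{thm:A}(i) and Theorem~\ref{thm:C}. The constructions for Theorem~\ref{thm:A}(ii) are given in \S\ref{sec:lower}. The corollaries and the limitations of our results are the subject of \S\ref{sec:examples}.

\section{Preliminaries on types}\label{sec:prelim}

From now on $k$ is fixed, $s=k-1$, and we write $\delta$ for $\delta_k$. We identify any ground set of size $n$ with $[n]$. The symmetric group acts transitively on $V(\sigma)$ and on the sunflowers of type $\sigma$. Hence a random set or sunflower is uniformly distributed as soon as its distribution is invariant under permutations of the ground set.

\begin{definition}
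Let $\rho,\theta>0$. A type $\sigma$ is \emph{$(\rho,\theta)$-saturated} if $\Lambda(\cF)\geq\theta(\mu(\cF)-\rho)$ for all $\cF\subseteq V(\sigma)$.
\end{definition}

A $(\rho,\theta)$-saturated type satisfies $\delta(\sigma)\leq\rho$. The next proposition allows us to shrink the kernel and to discard unused points.

\begin{proposition}\label{prop:basic}
Let $\sigma=(\ell,t,u)$ and $\sigma'=(\ell',t,u')$ be types with $\ell'\leq\ell$ and $u'\leq u$. Then:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\delta(\sigma)\leq1-1/k$;
\item $\delta(\sigma)\leq\delta(\sigma')$;
\item if $\sigma'$ is $(\rho,\theta)$-saturated, then so is $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
On average, a sunflower of type $\sigma$ has $k\mu(\cF)$ members in $\cF$. This is at most $k-1$ if $\cF$ is $\sigma$-free, which proves (i).

Given $\cF\subseteq V(\sigma)$, choose disjoint sets $X,Y\subseteq[n]$ with $|X|=\ell-\ell'$ and $|Y|=\ell'+kt+u'$ uniformly at random. Let $\cF'$ consist of the sets $G\in\binom{Y}{\ell'+t}$ with $X\cup G\in\cF$. Adding $X$ to each member of a sunflower of type $\sigma'$ on $Y$ gives a sunflower of type $\sigma$. By symmetry, $\Ex[\mu(\cF')]=\mu(\cF)$ and $\Ex[\Lambda(\cF')]=\Lambda(\cF)$. Both (ii) and (iii) follow.
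\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

In this section, we fix a prime $p$, integers $0\leq r<w$, and a finite $w$-uniform family $\cF$.

\begin{definition}\label{def:replace}
Let $F\in\cF$, and let $B$ be a set disjoint from $F$, which we call a \emph{pool}. We say that $F$ is \emph{replaceable from $B$} if there is a function $\lambda:\cF\to\F_p$ such that:
\begin{enumerate}[label=(\alph*)]
\item $\lambda(F)=1$;
\item $\lambda(G)=0$ unless $G\subseteq F\cup B$;
\item $\sum_{G\in\cF,\,G\supseteq S}\lambda(G)=0$ for every set $S$ with $|S|<w-r$.
\end{enumerate}
\end{definition}

In other words, sets of fewer than $w-r$ points cannot distinguish $F$ from a suitable linear combination of other members of $\cF$ inside $F\cup B$. Few sets fail to be replaceable.

\begin{lemma}[`Single replacement']\label{lem:single}
Let $Y$ be a finite set. The number of sets $F\in\cF$ with $F\subseteq Y$ that are not replaceable from $Y\setminus F$ is at most the number of sets $S\in\partial^{r+1}\cF$ with $S\subseteq Y$.
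\end{lemma}

\begin{proof}
Put $d=w-r-1$. Let $M$ be the matrix whose rows are indexed by the sets $G\in\cF$ with $G\subseteq Y$, whose columns are indexed by the sets $S\subseteq Y$ with $|S|\leq d$, and whose $(G,S)$-entry is $1$ if $S\subseteq G$ and $0$ otherwise.

If $F$ is not replaceable from $Y\setminus F$, then its row has coefficient zero in every $\F_p$-linear relation among the rows of $M$. So the rows of these sets $F$ are linearly independent over $\F_p$, and hence over $\Q$.

For $|S|\leq d$, the sum of the columns indexed by the $d$-sets containing $S$ is $\binom{w-|S|}{d-|S|}$ times the column indexed by $S$. Therefore the columns indexed by $d$-sets span the column space over $\Q$. Such a column is zero unless its index belongs to $\partial^{r+1}\cF$, which gives the required bound on the rank.
\end{proof}

The next lemma is the central step. It shows that replacements from different pools can be made to remove the same points from $F$.

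\begin{lemma}[`Simultaneous replacement']\label{lem:simult}
Suppose that $t\geq1$ is divisible by a power $q$ of $p$ with $q>sr$, and that $w\geq t+sr$. Let $F\in\cF$ be replaceable from each of the pools $B_1,\ldots,B_s$. Then there are sets $T\subseteq F$ and $P_i\subseteq B_i$, all of size $t$, such that $(F\setminus T)\cup P_i\in\cF$ for all $i\in[s]$.
\end{lemma}

\begin{proof}
Let $\lambda_i$ be a function as in Definition~\ref{def:replace} for the pool $B_i$. For $T,U\subseteq F$, define
\[ \nu_i(T)=\sum_{\substack{G\in\cF\\ F\setminus G=T}}\lambda_i(G),\qquad\qquad a_i(U)=\sum_{T\subseteq U}\nu_i(T)=\sum_{\substack{G\in\cF\\ G\supseteq F\setminus U}}\lambda_i(G). \]
Since $\cF$ is uniform, (a) gives $a_i(\varnothing)=1$. By (c), we have $a_i(U)=0$ whenever $|U|>r$. M\"obius inversion gives
\[ (-1)^{|T|}\nu_i(T)=\sum_{U\subseteq T}(-1)^{|U|}a_i(U). \]
Multiplying these $s$ identities, we obtain
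\begin{equation}\label{eq:product}
(-1)^{s|T|}\prod_{i=1}^s\nu_i(T)=\sum_{U\subseteq T}c(U),\qquad\text{where}\quad c(U)=\sum_{U_1\cup\cdots\cup U_s=U}\ \prod_{i=1}^s(-1)^{|U_i|}a_i(U_i).
\end{equation}
Put $R=sr$. Then $c(\varnothing)=1$, and $c(U)=0$ whenever $|U|>R$.

Fix $X\subseteq F$ with $|X|=t+R$. A set $U\subseteq X$ with $|U|\leq R$ lies in exactly $\binom{t+R-|U|}{R}$ of the $t$-subsets of $X$. In $\F_p[z]$ we have $(1+z)^t=(1+z^q)^{t/q}\equiv1\pmod{z^q}$. Since $R<q$, comparing coefficients of $z^R$ shows that
\[ \binom{t+R-|U|}{R}\equiv\binom{R-|U|}{R}\pmod p. \]
The right-hand side is $1$ for $U=\varnothing$ and $0$ otherwise. Hence the sum of \eqref{eq:product} over all $T\in\binom Xt$ equals $c(\varnothing)=1$.

It follows that some $T\in\binom Xt$ satisfies $\nu_i(T)\neq0$ for all $i$. For each $i$, choose $G_i\in\cF$ with $F\setminus G_i=T$ and $\lambda_i(G_i)\neq0$. The set $P_i=G_i\setminus F$ lies in $B_i$ by (b), and it has size $t$ because $|G_i|=|F|$.
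\end{proof}

If the pools are pairwise disjoint, then $F,G_1,\ldots,G_s$ form a $k$-sunflower with kernel $F\setminus T$ and petals $T,P_1,\ldots,P_s$. It remains to find a set that is replaceable from $s$ disjoint pools, and we do this by sampling.

\begin{proposition}\label{prop:admissible}
Let $t$ be $r$-admissible, let $u\geq0$, and put $b=t+\lfloor u/s\rfloor$. Then the type $(sr,t,u)$ is $(\rho,\theta)$-saturated, where
\[ \rho=s\Big(\frac{t+sr}{b+1}\Big)^{r+1},\qquad\qquad\theta=\binom{t+sr}{t}^{-1}\binom bt^{-s}. \]
If moreover $u\geq2s^2r$, then
\begin{equation}\label{eq:rho}
\rho\leq s\,(1+u/t)^{-(r+1)/(4s)}.
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:basic}(iii), we may assume for the first claim that $s$ divides $u$. Then $w=t+sr$ and $n=w+sb$. Let $p$ be a prime that has a power greater than $sr$ dividing $t$, and let $\cF\subseteq\binom{[n]}w$.

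Choose a partition $[n]=F\cup B_1\cup\cdots\cup B_s$ with $|F|=w$ and $|B_i|=b$ uniformly at random. Conditioned on $Y=F\cup B_i$, the set $F$ is uniform in $\binom Yw$. So by Lemma~\ref{lem:single}, the probability that $F$ belongs to $\cF$ but is not replaceable from $B_i$ is at most
\[ \binom{w+b}{w-r-1}\Big/\binom{w+b}{w}=\prod_{j=0}^r\frac{w-j}{b+1+j}\leq\frac\rho s. \]
Hence, with probability at least $\mu(\cF)-\rho$, the set $F$ belongs to $\cF$ and is replaceable from every $B_i$.

Now choose $t$-sets $T\subseteq F$ and $P_i\subseteq B_i$ uniformly and independently. Then
\[ \big(F,\ (F\setminus T)\cup P_1,\ \ldots,\ (F\setminus T)\cup P_s\big) \]
is a uniformly random sunflower of type $(sr,t,u)$. If $F$ is replaceable from every $B_i$, then by Lemma~\ref{lem:simult} at least one of the $1/\theta$ choices gives a sunflower in $\cF$. Therefore $\Lambda(\cF)\geq\theta(\mu(\cF)-\rho)$.

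For \eqref{eq:rho}, note that $sr<t$ by admissibility, that $b+1\geq t+u/s$, and that $sr\leq u/(2s)$. By Bernoulli's inequality,
\[ \frac{b+1}{t+sr}\geq1+\frac{u/s-sr}{t+sr}\geq1+\frac{u}{4st}\geq(1+u/t)^{1/(4s)}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (i) follows from Proposition~\ref{prop:admissible} and Proposition~\ref{prop:basic}(ii).

For (ii), choose $p$ as above. Assign each point of the ground set to one of the classes $W_1,\ldots,W_s$, uniformly and independently. Let $F\in\cF$. Since $w\geq t+sr$, Lemma~\ref{lem:simult} shows that there is always an $i$ for which $F$ is not replaceable from $W_i\setminus F$. By symmetry, this happens for $i=1$ with probability at least $1/s$. That event depends only on the points outside $F$, so it is independent of the event $F\subseteq W_1$, which has probability $s^{-w}$. Applying Lemma~\ref{lem:single} with $Y=W_1$ and taking expectations, we find
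\[ s^{-w-1}|\cF|\leq s^{-(w-r-1)}|\partial^{r+1}\cF|. \qedhere \]
\end{proof}

\section{Preliminaries on sums of types}\label{sec:sums}

We now prepare for petal sizes that are not admissible. Types are added coordinatewise. If $(G_1,\ldots,G_k)$ and $(H_1,\ldots,H_k)$ are sunflowers of types $\sigma_1$ and $\sigma_2$ on disjoint ground sets, then their \emph{union} $(G_1\cup H_1,\ldots,G_k\cup H_k)$ is a sunflower of type $\sigma_1+\sigma_2$.

Part (i) of the next proposition is the dependent random choice argument of \cite{KL}, applied to $k$-tuples. It is important for us that the bound does not involve $|V(\sigma_2)|$.

\begin{proposition}\label{prop:sum}
Let $\sigma_1$ and $\sigma_2$ be types.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every integer $h\geq1$, we have $\delta(\sigma_1+\sigma_2)\leq\delta(\sigma_1)^{1/h}+|V(\sigma_1)|^{s/h}\,\delta(\sigma_2)$.
\item If $\sigma_j$ is $(\rho_j,\theta_j)$-saturated for $j=1,2$, then $\sigma_1+\sigma_2$ is $(\rho_1+\rho_2/\theta_1,\ \theta_1\theta_2)$-saturated.
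\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cF\subseteq V(\sigma_1+\sigma_2)$. Split the ground set uniformly at random into a ground set for $\sigma_1$ and one for $\sigma_2$, and let $V_1,V_2$ be the resulting copies of $V(\sigma_1),V(\sigma_2)$. Define
\[ A=\{(G,H)\in V_1\times V_2\mid G\cup H\in\cF\},\qquad\qquad\alpha=\frac{|A|}{|V_1||V_2|}. \]
Then $\Ex[\alpha]=\mu(\cF)$. For $H\in V_2$, write $A_H=\{G\in V_1\mid(G,H)\in A\}$. For a sunflower $\mathbf G$ of type $\sigma_1$, let $N(\mathbf G)$ be the set of all $H\in V_2$ such that every member of $\mathbf G$ lies in $A_H$.

(i) Suppose that $\cF$ is $(\sigma_1+\sigma_2)$-free, and fix a splitting with $\alpha\geq\mu(\cF)$. Every $N(\mathbf G)$ is $\sigma_2$-free, so it has density at most $\delta(\sigma_2)$. Choose $H_1,\ldots,H_h\in V_2$ uniformly and independently, and let $\mathcal U=A_{H_1}\cap\cdots\cap A_{H_h}$. By convexity, $\Ex[|\mathcal U|]\geq\alpha^h|V_1|$. There are at most $|V_1|^k$ sunflowers of type $\sigma_1$, and each of them lies in $\mathcal U$ with probability at most $\delta(\sigma_2)^h$. Deleting one member from each sunflower in $\mathcal U$ leaves a $\sigma_1$-free family, so
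\[ \delta(\sigma_1)|V_1|\geq\alpha^h|V_1|-|V_1|^k\,\delta(\sigma_2)^h. \]
Thus $\alpha^h\leq\delta(\sigma_1)+|V_1|^s\delta(\sigma_2)^h$, and (i) follows by taking $h$-th roots.

(ii) Fix a splitting, and let $\mathbf G$ be a uniformly random sunflower of type $\sigma_1$. Then
\[ \Ex_{\mathbf G}[\mu(N(\mathbf G))]=\Ex_{H\in V_2}[\Lambda(A_H)]\geq\theta_1(\alpha-\rho_1). \]
So the union of $\mathbf G$ and an independent uniformly random sunflower of type $\sigma_2$ lies in $\cF$ with probability at least
\[ \Ex_{\mathbf G}[\Lambda(N(\mathbf G))]\geq\theta_2\big(\theta_1(\alpha-\rho_1)-\rho_2\big). \]
When the splitting is also random, this union is a uniformly random sunflower of type $\sigma_1+\sigma_2$. Averaging over the splitting proves (ii).
\end{proof}

To decompose $t$, we use a weak form of the three primes theorem with almost equal summands.

\begin{theorem}[{see \cite{BH}}]\label{thm:primes}
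Every sufficiently large odd integer $N$ is a sum of three primes, each of which is at least $N/4$.
\end{theorem}

\begin{lemma}\label{lem:split}
There is an absolute constant $m_0$ such that, whenever $m_0\leq m\leq t$, there are positive integers $t_0,t_1,t_2,t_3$ with sum $t$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item each $t_j$ is divisible by a prime power greater than $m/120$;
\item $t_1,t_2,t_3\leq m/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be a power of $3$ with $m/30<q\leq m/10$. The interval $[q,3q)$ contains two integers congruent to $t$ modulo $q$, and one of them is odd because $q$ is odd. Call it $t'$. Then $t'<m/3$, so $t_0=t-t'$ is a positive multiple of $q$. If $m_0$ is large enough, then Theorem~\ref{thm:primes} gives $t'=t_1+t_2+t_3$ with primes $t_j\geq q/4>m/120$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}(i) and Theorem~\ref{thm:C}}\label{sec:upper}

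In both proofs, we apply Proposition~\ref{prop:admissible} to the four summands from Lemma~\ref{lem:split}, and then use Proposition~\ref{prop:sum} three times.

\begin{proof}[Proof of Theorem~\ref{thm:A}(i)]
Put $m_1=\max(m_0,30/\eta)$. If $m<m_1$, then Proposition~\ref{prop:admissible} with $r=0$ gives
\[ \delta(\ell,t,u)\leq\delta(0,t,u)\leq s\,(1+u/t)^{-1/(4s)}\leq s\,e^{-E/(4sm_1)}. \]
So assume that $m\geq m_1$. Then $u\geq\eta(m-1)\geq\eta m/2\geq15$. Write $t=t_0+t_1+t_2+t_3$ as in Lemma~\ref{lem:split}, and define
\[ r=\Big\lfloor\frac{\eta m}{120s^2}\Big\rfloor,\qquad v=\lfloor u/4\rfloor,\qquad\sigma_j=(sr,t_j,v)\quad(0\leq j\leq3). \]
Since $4sr\leq m/30\leq\ell$ and $4v\leq u$, Proposition~\ref{prop:basic}(ii) shows that it suffices to bound $\delta(\sigma_0+\sigma_1+\sigma_2+\sigma_3)$.

We first estimate the four pieces. Each $t_j$ is $r$-admissible, because $sr\leq m/120$. Furthermore, $v\geq u/5\geq\eta m/10\geq2s^2r$, and $1+v/t_j\geq(1+u/t_j)^{1/5}$. Hence \eqref{eq:rho} gives
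\[ \delta(\sigma_j)\leq s\,(1+u/t_j)^{-c_1m},\qquad\text{where}\quad c_1=\frac{\eta}{2400s^3}. \]
Put $L=m\log(1+u/m)$, and note that $L\geq E>0$. Since $t_0\leq t$ and $t_1,t_2,t_3\leq m$, we get
\begin{equation}\label{eq:pieces}
\delta(\sigma_0)\leq s\,e^{-c_1E}\qquad\text{and}\qquad\delta(\sigma_j)\leq s\,e^{-c_1L}\quad(j=1,2,3).
\end{equation}
For $j=1,2,3$, the sets in $V(\sigma_j)$ have size $sr+t_j\leq m$, and their ground set has at most $km+u$ points. Also, $L\geq m\log(1+\eta/2)\geq\eta m/3$. Therefore
\begin{equation}\label{eq:size}
|V(\sigma_j)|\leq\binom{km+u}{m}\leq(ek)^me^L\leq e^{C_1L},\qquad\text{where}\quad C_1=1+\frac{3\log(ek)}{\eta}.
\end{equation}

Now we combine the pieces. Put $\kappa=c_1/(3sC_1)\leq1/2$. Suppose that a type $\tau$ satisfies $\delta(\tau)\leq\beta e^{-\gamma E}$ for some $\beta>0$ and $0<\gamma\leq1$. Since $sC_1L/(\gamma E)\geq1$, there is an integer $h$ with
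\[ \frac{2sC_1L}{\gamma E}\leq h\leq\frac{3sC_1L}{\gamma E}. \]
For $j\in\{1,2,3\}$, Proposition~\ref{prop:sum}(i), together with \eqref{eq:pieces} and \eqref{eq:size}, gives
\[ \delta(\sigma_j+\tau)\leq s\,e^{-c_1L/h}+e^{sC_1L/h}\beta e^{-\gamma E}\leq s\,e^{-\kappa\gamma E}+\beta e^{-\gamma E/2}\leq(s+\beta)\,e^{-\kappa\gamma E}. \]
Starting from $\tau=\sigma_0$ and applying this three times, we find
\[ \delta(\sigma_0+\sigma_1+\sigma_2+\sigma_3)\leq4s\,e^{-\kappa^3c_1E}. \]
The theorem follows with $c=\min(\kappa^3c_1,\,1/(4sm_1))$.
\end{proof}

For the counting result, we give the four pieces kernels of very different sizes.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $\eta\leq1$. Let $\mathsf H(y)=-y\log y-(1-y)\log(1-y)$, so that $\binom ni\leq e^{\mathsf H(y)n}$ whenever $i\leq yn$ and $y\leq1/2$. Put $\varphi(x)=k\,\mathsf H(2sx)$. Since $\varphi(x)\to0$ as $x\to0$, we can choose $x_3>x_2>x_1>x_0>0$, in this order, such that
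\[ x_3\leq\frac{\eta}{120s^2},\qquad\varphi(x_3)\leq\frac\gamma5,\qquad\varphi(x_{j-1})\leq\frac{x_j^2}{48}\quad(j=1,2,3). \]

We have $m\geq\eta n$, so for large $n$ we may write $t=t_0+t_1+t_2+t_3$ as in Lemma~\ref{lem:split}. Put $r_j=\lfloor x_jn\rfloor$ and $\sigma_j=(sr_j,t_j,2s^2r_j)$. Then $t_j$ is $r_j$-admissible. By Proposition~\ref{prop:admissible}, the type $\sigma_j$ is $(\rho_j,\theta_j)$-saturated, where for large $n$
\[ \theta_j^{-1}=\binom{t_j+sr_j}{sr_j}\binom{t_j+2sr_j}{2sr_j}^s\leq e^{\varphi(x_j)n},\qquad\rho_j\leq s\Big(1+\frac{2s^2r_j}{n}\Big)^{-x_jn/(4s)}\leq e^{-x_j^2n/8}. \]
The first and last coordinates of $\sigma_0+\sigma_1+\sigma_2+\sigma_3$ are at most $\eta n$. So Proposition~\ref{prop:sum}(ii) and Proposition~\ref{prop:basic}(iii) show that $(\ell,t,u)$ is $(\rho,\theta)$-saturated, with $\theta=\theta_0\theta_1\theta_2\theta_3\geq e^{-4\gamma n/5}$ and
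\[ \rho=\sum_{j=0}^3\frac{\rho_j}{\theta_0\cdots\theta_{j-1}}\leq\sum_{j=0}^3e^{-x_j^2n/8+3x_j^2n/48}\leq4e^{-x_0^2n/16}. \]
Take $0<\varepsilon<\min(x_0^2/16,\gamma/5)$. If $\mu(\cF)\geq e^{-\varepsilon n}$ and $n$ is large, then $\Lambda(\cF)\geq\frac12\theta e^{-\varepsilon n}\geq e^{-\gamma n}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}(ii)}\label{sec:lower}

We use three constructions of familiar kinds: codes, stars, and families whose members meet a fixed set in unusually many points.

We start with codes. A given $g$-subset $G$ of $[N]$ satisfies $|G\setminus G'|=t$ for exactly $\binom gt\binom{N-g}t$ sets $G'\in\binom{[N]}g$. So a greedy choice gives a family $\cC\subseteq\binom{[N]}g$ that contains no such pair and has density
\begin{equation}\label{eq:greedy}
\mu(\cC)\geq\Big(1+\binom gt\binom{N-g}t\Big)^{-1}.
\end{equation}
For $k\geq3$, we can blow up such a code to get a bound that does not depend on $\ell$. A similar blow-up was used by Tang and Zhang \cite{TZ}.

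\begin{lemma}\label{lem:code}
If $k\geq3$, then $\delta(\ell,t,u)\geq(4(s+u/t))^{-3t}$.
\end{lemma}

\begin{proof}
Put $g=n-w=st+u\geq2t$ and $N=\lceil g^2/t\rceil$, so that $2g\leq N\leq2g^2/t$. The family $\cC$ from \eqref{eq:greedy} satisfies
\[ \mu(\cC)^{-1}\leq\binom gt\binom Nt\leq\big(2e^2(g/t)^3\big)^t. \]
Choose a map $\psi:[n]\to[N]$ uniformly at random. Let $\cF$ consist of the sets $F\in\binom{[n]}w$ such that $\psi$ is injective on $[n]\setminus F$ and $\psi([n]\setminus F)\in\cC$. Then
\[ \Ex[\mu(\cF)]=\mu(\cC)\prod_{i=0}^{g-1}\Big(1-\frac iN\Big)\geq\mu(\cC)\,e^{-g^2/N}\geq\big(2e^3(g/t)^3\big)^{-t}\geq(4g/t)^{-3t}. \]

It remains to show that $\cF$ is $(\ell,t,u)$-free. Suppose that $F_1,\ldots,F_k\in\cF$ form a sunflower of this type, with kernel $K$. Since $k\geq3$, any two points outside $K$ are both missed by some $F_i$. Hence $\psi$ is injective on $[n]\setminus K$. But then $|\psi([n]\setminus F_1)\setminus\psi([n]\setminus F_2)|=t$, contrary to the choice of $\cC$.
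\end{proof}

The next construction is needed when both $\ell$ and $u$ are small compared to $t$.

\begin{lemma}\label{lem:threshold}
For all $k\geq2$ and $0<\eta\leq1$ there are $0<\zeta<1$ and $C>0$ such that, if $\ell<t$ and $\eta\ell\leq u<\zeta t-1$, then $\delta(\ell,t,u)\geq e^{-C(1+mu/t)}$.
\end{lemma}

\begin{proof}
We take $\zeta\leq\eta/2$, to be decreased later. The assumptions give $m=\ell+1$, $\eta m\leq u+1$ and $n\leq(k+2)t$. Put $y=\lfloor\eta mt/(2(u+1))\rfloor$. Then
\begin{equation}\label{eq:y}
\frac{\eta m}{4\zeta}\leq\frac{\eta mt}{4(u+1)}\leq y\leq\frac t2.
\end{equation}
Every sunflower of type $(\ell,t,u)$ satisfies $\sum_{i=1}^k|F_i\cap[y]|\leq y+s\ell$. So the sets $F\in\binom{[n]}w$ with $|F\cap[y]|>(y+s\ell)/k$ form an $(\ell,t,u)$-free family.

Let $X=|F\cap[y]|$ for a uniformly random $F\in\binom{[n]}w$, and let $x=yw/n$ be its mean. Since $kw\geq n-u$ and $yu/n\leq m$, we have $(y+s\ell)/k\leq x+2m$. Hence
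\[ \delta(\ell,t,u)\geq\Pr[X>x+2m]. \]
The variance of $X$ is at most $y/4$, so $\Pr[|X-x|\leq\sqrt y]\geq3/4$. We will shift this event upwards by $a=\lfloor\sqrt y\rfloor+2m+1$. Put $\xi=3(k+2)a/y$. Since $a/y\leq y^{-1/2}+3m/y$, it follows from \eqref{eq:y} that $\xi\leq1/2$ if $\zeta$ is small enough.

For integers $i$ with $|i-x|\leq2a$, consider the ratio
\[ \frac{\Pr[X=i+1]}{\Pr[X=i]}=\frac{(y-i)(w-i)}{(i+1)(n-y-w+i+1)}. \]
The four factors on the right differ by at most $3a$ from
\[ \frac{y(n-w)}n,\qquad\frac{w(n-y)}n,\qquad\frac{yw}n,\qquad\frac{(n-y)(n-w)}n, \]
respectively. Each of these numbers is at least $y/(k+2)$, and the first two have the same product as the last two. So all four factors are positive, the ratio is well defined, and it is at least $(1-\xi)^2/(1+\xi)^2\geq e^{-6\xi}$.

It follows that $\Pr[X=j+a]\geq e^{-6a\xi}\Pr[X=j]$ whenever $|j-x|\leq\sqrt y$. For such $j$ we have $j+a>x+2m$. Therefore
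\[ \delta(\ell,t,u)\geq\tfrac34e^{-6a\xi}=\tfrac34e^{-18(k+2)a^2/y}. \]
Finally, by \eqref{eq:y} and $m\leq t$,
\[ \frac{a^2}y\leq2+\frac{18m^2}y\leq2+\frac{72\,m(u+1)}{\eta t}\leq2+\frac{72}\eta\Big(1+\frac{mu}t\Big). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii)]
Let $\zeta$ be as in Lemma~\ref{lem:threshold}. Implied constants may depend on $k$ and $\eta$. There are three cases.
\begin{itemize}
\item \textbf{Case 1:} $\ell\geq t$. Then $m=t$ and $u\geq\eta t$. If $k\geq3$, then Lemma~\ref{lem:code} gives
\[ \log(1/\delta)\leq3t\log(4(s+u/t))=O(E). \]
If $k=2$ and $u\geq\ell$, then $w\leq t+u=n-w$. Applying \eqref{eq:greedy} with $N=n$ and $g=w$, we get $1/\delta\leq2(e(1+u/t))^{2t}$, so again $\log(1/\delta)=O(E)$.

\item \textbf{Case 2:} $\ell<t$ and $u+1\geq\zeta t$. Then $m=\ell+1$. The sets containing $[\ell+1]$ form an $(\ell,t,u)$-free family of density
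\[ \prod_{i=0}^\ell\frac{w-i}{n-i}\geq(k+u/t)^{-m}. \]
Hence $\log(1/\delta)=O\big(m\log(1+(u+1)/t)\big)$. This suffices, because
\[ m\log(1+(u+1)/t)\leq E+m/t\leq E+1. \]

\item \textbf{Case 3:} $\ell<t$ and $u+1<\zeta t$. Then $u/t\leq1$, so $mu/t\leq2E$, and Lemma~\ref{lem:threshold} gives $\log(1/\delta)=O(1+E)$. \qedhere
\end{itemize}
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Applications to non-uniform families and codes}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
We may assume that $\eta\leq1$. Suppose that $\cF\subseteq2^{[n]}$ contains no $k$-sunflower with a kernel of size $\ell$. By Hoeffding's inequality, at most $2^{n+1}e^{-\eta^2n/(2k^2)}$ subsets of $[n]$ have a size $w$ with $|w-n/2|>\eta n/(2k)$. For every other size $w$, the assumption on $\ell$ gives
\[ \ell\geq\eta n,\qquad t=w-\ell\geq\eta n/2,\qquad u=n-kw+(k-1)\ell\geq\eta n/2. \]
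So Theorem~\ref{thm:A}(i) applies with $\eta/2$ in place of $\eta$, and $E\geq\frac12\eta n\log(1+\eta/2)$. Thus $\cF$ has density at most $4ke^{-c'n}$ in each of these layers, for some $c'=c'(k,\eta)>0$. Summing over all layers proves the corollary.
\end{proof}

\begin{example}\label{ex:range}
If $\ell\geq n/2$, then no two distinct sets of size at most $n/2$ meet in $\ell$ points. If $\ell<\frac{k-2}{2k-2}n$, then no $k$ subsets of $[n]$ of size at least $n/2$ form a sunflower with a kernel of size $\ell$, since their union would have at least $kn/2-(k-1)\ell>n$ points. In both cases we get a family of at least $2^{n-1}$ sets. So the range in Corollary~\ref{cor:D} is optimal.
\end{example}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Identify a word $z\in[q]^N$ with the set $\{(i,z_i)\mid i\in[N]\}\subseteq[N]\times[q]$. Then the required $k$ words are precisely a sunflower of type $(N-t,t,u)$, where $n=qN$ and $u\geq(q-k)N$. For $q\geq2k$ we have $u\geq t$, $1+u/t\geq q/2$ and $m\geq\eta N$. Let $c$ be the constant from Theorem~\ref{thm:A} for the parameters $k$ and $1$. A code without such a sunflower satisfies
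\[ |\cC|\leq4k\,(q/2)^{-c\eta N}\binom{qN}{N}\leq4k\,(q/2)^{-c\eta N}(eq)^N. \]
For large $q$, this is less than $q^{(1-c\eta/2)N}$ for every $N\geq1$.
\end{proof}

\subsection{Sunflowers that leave few points unused}

\begin{example}
For $k=2$, taking complements exchanges the kernel with the unused points, so $\delta_2(\ell,t,u)=\delta_2(u,t,\ell)$. We may therefore assume that $u\geq\ell$. Hence Theorem~\ref{thm:A} determines $\log(1/\delta_2)$ up to an absolute constant factor for all parameters of the Erd\H{o}s--S\'os problem.
\end{example}

\begin{example}
For $k\geq3$ there is no such symmetry. Fix $t$ and $u$ with $u\geq t$, and let $\ell\to\infty$. By the previous example, $\delta_2(\ell,t,u)\to0$. In contrast, Theorem~\ref{thm:A} gives $\delta_k(\ell,t,u)=(1+u/t)^{-\Theta_k(t)}$ for all $k\geq3$ and $\ell\geq t$.

After taking complements, $\lim_{\ell\to\infty}\delta_k(\ell,t,u)$ is the Tur\'an density of the hypergraph with the $k$ edges $U\cup\bigcup_{j\neq i}P_j$ for $i\in[k]$. Here $U,P_1,\ldots,P_k$ are disjoint, $|U|=u$ and $|P_j|=t$. So for $k\geq3$ and $u\geq t$, this Tur\'an density is $(1+u/t)^{-\Theta_k(t)}$.
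\end{example}

\begin{remark}\label{rem:open}
Suppose that $k\geq3$ and $u<\min(\ell,t)$. By Proposition~\ref{prop:basic}(ii) and Theorem~\ref{thm:A}(i), we still have
\[ \delta_k(\ell,t,u)\leq\delta_k(u,t,u)\leq4k\,e^{-cu^2/(2t)}, \]
where $c$ depends only on $k$. When $u=o(\min(\ell,t))$, the exponent $u^2/t$ is of smaller order than $E$, and we do not know the true order of $\log(1/\delta_k)$. The loss occurs in Proposition~\ref{prop:admissible}, which is useful only if each pool is at least as large as the set that is being replaced. This forces $r=O(u)$, however large the kernel is.
\end{remark}

\end{document}
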